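\documentclass[10pt,a4paper]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm,enumerate}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{The Theorem of Br\"ocker and Scheiderer in Polynomial Time:\\ The Price Is One Inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By the Theorem of Br\"ocker and Scheiderer, every finite system of strict polynomial inequalities in $d$ real variables is equivalent to a system of $d$ such inequalities. We show that an equivalent system of $d+1$ inequalities can be computed in deterministic polynomial time. Here the polynomials have integer coefficients and are given by arithmetic circuits, $d$ is part of the input, and nothing is assumed about the solution set. The number $d+1$ is optimal: for an explicit convex set given by $d+1$ inequalities of degree at most two, every representation by $d$ inequalities needs circuits of exponential size, even if arbitrary real constants are allowed. For fixed $d$ we compute, in polynomial time, all coefficients of $d+1$ integer polynomials representing a given elementary open set, and of $(d+1)(d+2)/2$ integer polynomials representing a given elementary closed set. Over the rationals both numbers are best possible.
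\end{abstract}

\noindent\emph{2020 Mathematics Subject Classification.} Primary: 14P10. Secondary: 14Q20, 14T90, 68Q17.

\smallskip
\noindent\emph{Key words and phrases.} Arithmetic circuit, elementary symmetric function, semi-algebraic set, simultaneous Diophantine approximation, Theorem of Br\"ocker and Scheiderer, tropical circuit.

\section{Introduction}

Let $x=(x_1,\ldots,x_d)$. For $p_1,\ldots,p_s\in\R[x]$ we consider the sets
\begin{align*}
P_0=(p_1,\ldots,p_s)_{>0}&:=\{x\in\R^d: p_1(x)>0,\ldots,p_s(x)>0\},\\
P=(p_1,\ldots,p_s)_{\ge0}&:=\{x\in\R^d: p_1(x)\ge0,\ldots,p_s(x)\ge0\}.
\end{align*}
They are called the \emph{elementary open} and the \emph{elementary closed} semi-algebraic set \emph{represented} by $p_1,\ldots,p_s$. The Theorem of Br\"ocker and Scheiderer \cite{Bro91,Sch89} asserts that, however large $s$ is, $P_0$ can be represented by $d$ polynomials and $P$ by $d(d+1)/2$ polynomials. Its proofs rest on quadratic forms and spaces of orderings; see \cite{ABR96,BCR98}. Once existence is known, a short representation can be found by exhaustive search, and degree bounds are studied in \cite{BM98}. The lack of an explicit construction was pointed out in \cite{GH03,BGH05,Ave08}. We give such a construction, and we determine exactly how far the number of strict inequalities can be reduced in polynomial time.

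When $d$ varies, lists of coefficients are too long to be a useful encoding, and we use the customary substitute. A \emph{circuit} (or straight-line program) of \emph{size} $L$ is a sequence of $L$ polynomials which starts with $x_1,\ldots,x_d,1$, and in which each further member is specified as the sum, difference, or product of two earlier ones. The circuit \emph{computes} each of its members. A \emph{real circuit} may also have arbitrary real numbers as members. A dense or sparse list of integer coefficients can be converted into a circuit in polynomial time. All running times refer to Turing machines.

Our main results are the following three theorems.

\begin{theorem}\label{main:upper}
There is a deterministic polynomial-time algorithm that gets a circuit computing $p_1,\ldots,p_s\in\Z[x_1,\ldots,x_d]$ and returns a circuit computing $d+1$ polynomials $q_0,\ldots,q_d\in\Z[x_1,\ldots,x_d]$ with
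\[
(p_1,\ldots,p_s)_{>0}=(q_0,\ldots,q_d)_{>0}.
\]
\end{theorem}

The running time is polynomial in $d$ as well. The algorithm solves no equations and eliminates no quantifiers. It substitutes $p_1,\ldots,p_s$ into polynomials that depend only on $s$, $d$, and the size of the input. The remaining step, from $d+1$ to $d$, is always possible by the Theorem of Br\"ocker and Scheiderer, but its cost can be exponential.

\begin{theorem}\label{main:lower}
Let $d\ge2$ and $\ell(x):=1+\sum_{j=1}^{d-1}2^{j-1}x_j$. Let $P_0$ and $P$ be the bounded convex sets represented by the $d+1$ polynomials
\[
x_1(1-x_1),\ \ldots,\ x_{d-1}(1-x_{d-1}),\quad \ell(x)-x_d^2,\quad x_d .
\]
Suppose that $q_1,\ldots,q_d\in\R[x]$ satisfy $P_0=(q_1,\ldots,q_d)_{>0}$ or $P=(q_1,\ldots,q_d)_{\ge0}$. Then every real circuit computing $q_1,\ldots,q_d$ has size at least $2^{d/2}/(5d)$.
\end{theorem}

This bound does not depend on any complexity-theoretic hypothesis. In fixed dimension we can dispense with circuits, and we can treat closed sets too.

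\begin{theorem}\label{main:fixed}
For every fixed $d$ there is a deterministic polynomial-time algorithm that gets $p_1,\ldots,p_s\in\Z[x]$ and returns $d+1$ integer polynomials representing $P_0$, and $(d+1)(d+2)/2$ integer polynomials representing $P$. Input and output are dense lists of coefficients.
\end{theorem}

Neither number in Theorem~\ref{main:fixed} can be lowered as long as the output has rational coefficients; see Remark~\ref{rem:rational}. Whether closed sets can be handled in polynomial time when $d$ varies remains open.

Let us compare these statements with earlier work. For polyhedra, constructions were given by Bernig \cite{Ber98}, Gr\"otschel and Henk \cite{GH03}, Bosse, Gr\"otschel, and Henk \cite{BGH05}, and Averkov and Henk \cite{AH11}. This line of research led to the theorem of Averkov and Br\"ocker \cite{AB12} that $d$ polynomials suffice for every $d$-dimensional polyhedron. For non-linear systems the closest result, and our starting point, is the following one from \cite{Ave08}; see also \cite{AB12}.

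\begin{theorem}[Averkov 2008]\label{thm:averkov}
Let $P$ be non-empty and bounded, and let $n<s$ be the largest number of the $p_i$ that vanish at one point of $P$. Then one can construct $n+1$ polynomials representing both $P$ and $P_0$. If the number $n$ is attained at only finitely many points, then $n$ polynomials suffice.
\end{theorem}

Here $n$ is not bounded in terms of $d$, and the construction repeatedly calls a decision procedure for the reals. To our knowledge, no polynomial-time reduction of an arbitrary system to a number of inequalities depending only on $d$ has been published. The set in Theorem~\ref{main:lower} satisfies all assumptions of Theorem~\ref{thm:averkov}, with $n=d$. Hence the second assertion of Theorem~\ref{thm:averkov} has no efficient version in variable dimension.

Theorem~\ref{main:upper} is derived from an approximation result for the positive orthant $\R^s_{>0}$. Logarithms are taken to base two, and $\log|y|$ is formed coordinatewise. For integers $s>d\ge0$ and $N\ge1$, let $Y(s,d,N)$ be the set of all $y\in(\R\setminus\{0\})^s$ with the following property: every $(d+1)$-element subset of $\{1,\ldots,s\}$ contains the support of a vector $\beta\in\Z^s$ such that
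\begin{equation}\label{eq:short}
\beta\ne0,\qquad \|\beta\|_\infty\le2^N,\qquad \bigl|\ip{\beta}{\log|y|}\bigr|\le2^N.
\end{equation}
Apart from points with a zero coordinate, $Y(s,d,N)$ contains the images of all polynomial maps $\R^d\to\R^s$ that have small circuits (Lemma~\ref{lem:image}).

\begin{theorem}\label{thm:inner}
In time polynomial in $s$ and $N$ one can construct a circuit computing $Q_0,\ldots,Q_d\in\Z[y_1,\ldots,y_s]$ such that
\[
Y(s,d,N)\cap\R^s_{>0}\ \subseteq\ (Q_0,\ldots,Q_d)_{>0}\ \subseteq\ \R^s_{>0}.
\]
\end{theorem}

The idea is to replace $y_1,\ldots,y_s$ by bounded rational functions $z_1,\ldots,z_s$ with two properties. First, $z_i$ has the sign of $y_i$ as long as $y_1,\ldots,y_{i-1}$ are positive. Second, at each point of $Y(s,d,N)\cap\R^s_{>0}$ at most $d$ of the $z_i$ are small. This creates the situation of Theorem~\ref{thm:averkov} with $n=d$, and we finish as in \cite{Ave08}, with $d$ elementary symmetric functions and one sum of even powers. A first choice of $z_i$ is an explicit sum with exponentially many terms. We then shorten it to $s^2+1$ terms by running lattice basis reduction inside the circuit.

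Section~\ref{sec:prelim} collects the tools that we quote. Section~\ref{sec:approx} contains the explicit formula (Theorem~\ref{thm:outer}) and the proof of Theorem~\ref{thm:inner}. Theorems~\ref{main:upper}--\ref{main:fixed} are proved in Section~\ref{sec:main}.

\section{Preliminaries from real algebraic geometry and complexity theory}\label{sec:prelim}

For a polynomial $F$, let $\|F\|_1$ be the sum of the absolute values of its coefficients. By induction, each member $F$ of a circuit of size $L$ satisfies $\deg F\le2^L$ and $\|F\|_1\le2^{2^L}$. For $\alpha\in\Z^s$ we write $y^\alpha:=y_1^{\alpha_1}\cdots y_s^{\alpha_s}$. The $k$-th elementary symmetric function of $z\in\R^s$ is denoted by $\sigma_k(z)$. The next fact is seen by looking at the roots of $\prod_i(t+z_i)$; see \cite[Proposition~4.1]{Ave08}.

\begin{proposition}[Bernig 1998]\label{prop:bernig}
The numbers $z_1,\ldots,z_s\in\R$ are all positive (all non-negative) if and only if $\sigma_1(z),\ldots,\sigma_s(z)$ are all positive (all non-negative).
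\end{proposition}

The following three results are, in this order, \cite[Proposition~1.39]{LLL82}, a consequence of \cite[Theorem~1.1]{RBG01}, and a consequence of cylindrical algebraic decomposition \cite[Chapter~11]{BPR06}.

\begin{theorem}[Lenstra, Lenstra \& Lov\'asz 1982]\label{thm:lll}
Given $a\in\Q^s$ and a rational $\eps\in(0,1)$, one can find in polynomial time $v\in\Z^s$ and an integer $\lambda$ with $1\le\lambda\le2^{s(s+1)/4}\eps^{-s}$ and $\|v-\lambda a\|_\infty\le\eps$.
\end{theorem}

\begin{theorem}[R\'onyai, Babai \& Ganapathy 2001]\label{thm:patterns}
Let $F_1,\ldots,F_m$ be complex polynomials of degree at most $D$ in $L$ variables. As $c$ ranges over $\C^L$, at most $(mD+1)^L$ different sets $\{i:F_i(c)=0\}$ occur.
\end{theorem}

\begin{theorem}[Collins 1975]\label{thm:qe}
A first-order formula over the reals, with a fixed number of variables and densely encoded integer polynomials, can be converted in polynomial time into an equivalent quantifier-free formula.
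\end{theorem}

Let $F$ be the product of the non-zero polynomials in a quantifier-free formula. The truth value of the formula is locally constant where $F\ne0$. So if the set defined in Theorem~\ref{thm:qe} has no interior points, we obtain in polynomial time a non-zero integer polynomial vanishing on it.

We also use two standard facts. By Siegel's lemma, a system of at most $K/2$ homogeneous linear equations in $K$ unknowns, with integer coefficients of absolute value at most $A\ge1$, has a non-zero integer solution with entries of absolute value at most $KA$. Furthermore, a polynomial-time algorithm can be simulated, on inputs of a given length, by a Boolean circuit constructible in polynomial time \cite[Chapter~6]{AB09}.

A \emph{tropical circuit} is defined like a circuit, but it starts with $w_1,\ldots,w_s,0$ and uses the operations $+$, $-$, and $\max$. It can form minima and absolute values in $O(1)$ steps, and it can multiply by a $b$-digit integer in $O(b)$ steps. Tropical circuits correspond to subtraction-free circuits with division in a well-known way; see, e.g., \cite{FGK16}.

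\begin{proposition}\label{prop:trop}
Let $G:\R^s\to\R$ be computed by a tropical circuit of size $n$. Then $G$ is $2^n$-Lipschitz with respect to $\|\cdot\|_\infty$. Replace $w_j,0,+,-,\max$ by $y_j,1,\times,\div,+$, respectively, and let $W$ be the function that replaces $G$. For $y\in\R^s_{>0}$ all members of the new circuit are positive, and
\[
|\log W(y)-G(\log y)|\le2^n .
\]
\end{proposition}
\begin{proof}
Use induction along the circuit. A sum or difference at most doubles the Lipschitz constant and the error. A maximum does not increase the Lipschitz constant, and it adds at most one to the error, since $0\le\log(a+b)-\max\{\log a,\log b\}\le1$ for $a,b>0$.
\end{proof}

\section{Approximation results}\label{sec:approx}

Throughout this section $s>d$. We start with a quantitative form of Bergman's observation \cite{Ber71} that, on a logarithmic scale, a variety of dimension $d$ stays close to finitely many rational subspaces of dimension $d$.

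\begin{lemma}\label{lem:image}
Let $y\in(\R\setminus\{0\})^s$. Each of the following conditions implies $y\in Y(s,d,N)$.
\begin{enumerate}[I.]
\item Any $d+1$ coordinates of $y$ form a zero of a non-zero polynomial $F$ such that $\deg F\le2^N$, $\|F\|_1\le2^{2^N}$, and the non-zero coefficients of $F$ have absolute value at least one.
\item We have $y=(p_1(x),\ldots,p_s(x))$ with $x\in\R^d$, the $p_i$ are computed by a circuit of size $L$, and $N=(d+1)(d+L)+3$.
\end{enumerate}
\end{lemma}
\begin{proof}
I. Since $F$ vanishes at a point without zero coordinates, it has at least two monomials. Let $y^\gamma$ and $y^{\gamma'}$ be those with the largest and the second largest absolute value at this point. Then $|y^{\gamma'}|\le|y^\gamma|\le\|F\|_1|y^{\gamma'}|$, so $\beta:=\gamma-\gamma'$ satisfies \eqref{eq:short}.

II. Let $f_0,\ldots,f_d$ be among the $p_i$. Put $D:=(d+1)2^L$, $E:=2D^d$, and $K:=E^{d+1}$. Each of the $K$ products $f_0^{\gamma_0}\cdots f_d^{\gamma_d}$ with $0\le\gamma_j<E$ has degree less than $DE$ and norm at most $2^{DE}$. A linear relation among them is thus a solution of at most $(DE)^d=K/2$ equations. Siegel's lemma gives a non-zero integer polynomial $F$ with $F(f_0,\ldots,f_d)=0$, $\deg F\le DE$, and $\|F\|_1\le K^22^{DE}\le2^{3DE}$. Since $3DE=6D^{d+1}\le2^N$, Part~I applies.
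\end{proof}

Put
\[
H:=(d+1)!\,2^{(d+2)N}.
\]
For $1\le i\le s$ let $A_i$ be the set of all $\alpha\in\Z^s$ with at most $d+1$ non-zero entries and $\|\alpha\|_1\le H$, such that
\[
\alpha_i\text{ is odd and }\alpha_{i+1},\ldots,\alpha_s\text{ are even.}
\]
We call the index $i$ \emph{redundant} for $y$ if $|\ip{\alpha}{\log|y|}|\le H$ for some $\alpha\in A_i$. The next lemma plays the role that value groups modulo two play in the classical theory \cite[Chapter~VI]{ABR96}.

\begin{lemma}\label{lem:redundant}
For every $y\in Y(s,d,N)$ at least $s-d$ indices are redundant.
\end{lemma}
\begin{proof}
Let $w:=\log|y|$. Choose an inclusion-maximal set $I\subseteq\{1,\ldots,s\}$ that contains the support of no vector satisfying \eqref{eq:short}. Then $n:=|I|\le d$. For $i\notin I$ take a vector $\beta$ satisfying \eqref{eq:short} and supported in $I\cup\{i\}$. It has $\beta_i\ne0$, and we put $a_i:=(-\beta_j/\beta_i)_{j\in I}\in\Q^I$. For $i\in I$ let $a_i$ be the $i$-th unit vector of $\Q^I$. With $w_I:=(w_j)_{j\in I}$ we have
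\begin{equation}\label{eq:near}
|w_i-\ip{a_i}{w_I}|\le2^N\qquad(1\le i\le s).
\end{equation}
Moreover, there are integers $1\le m_i\le2^N$ such that $m_ia_i$ is an integer vector with entries of absolute value at most $2^N$.

The group $\Lambda$ generated by $a_1,\ldots,a_s$ is free of rank $n$. Let $\bar a_i$ be the class of $a_i$ in the $\mathbb F_2$-vector space $\Lambda/2\Lambda$. Let $J$ consist of those $j$ for which $\bar a_j$ is not in the span of $\bar a_1,\ldots,\bar a_{j-1}$. Then $(\bar a_j)_{j\in J}$ is a basis, so $|J|=n$. We show that every $i\notin J$ is redundant.

By Cramer's rule, the $n+1$ vectors $m_ja_j$ with $j\in J\cup\{i\}$ satisfy a non-trivial integer relation with coefficients of absolute value at most $n!\,2^{nN}$. Hence there is $\alpha\in\Z^s$, supported in $J\cup\{i\}$ and with coprime entries, such that
\[
\sum_j\alpha_ja_j=0,\qquad\|\alpha\|_1\le(d+1)!\,2^{(d+1)N}.
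\]
Modulo two, $\alpha$ is a non-trivial relation among the $\bar a_j$ with $j\in J\cup\{i\}$. There is only one such relation, and by the choice of $J$ it expresses $\bar a_i$ through vectors $\bar a_j$ with $j<i$. Thus $\alpha\in A_i$. Finally, \eqref{eq:near} gives $|\ip{\alpha}{w}|\le2^N\|\alpha\|_1\le H$.
\end{proof}

Next we need one function that tests many inequalities up to a very small tolerance. Let
\[
\psi(t):=\frac{2t}{1+t^2}.
\]
This function is odd and satisfies
\begin{equation}\label{eq:psi}
2^{-|\log t|}\le\psi(t)\le1\qquad(t>0).
\end{equation}
Define $S_0(t):=t$, $S_{m+1}(t):=S_m\bigl(\psi(2^{2^m}t)\bigr)$, and
\[
g_m(t_1,\ldots,t_K):=\sum_{k=1}^K\bigl(1-S_m(t_k)\bigr)^{2K}.
\]
Sums of even powers are used in the same way in \cite{GH03,Ave08}. The inner function $S_m$ is a scaled Newton iteration for the sign function, in the spirit of Zolotarev and Newman \cite{New64}. It is computed by $O(m+1)$ arithmetic operations.

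\begin{lemma}\label{lem:test}
Let $t\in[-1,1]^K$, $\tau:=\min_kt_k$, and $\delta:=2^{-2^m}$. Then
\[
\tau\ge\delta\ \Rightarrow\ g_m(t)<1\ \Rightarrow\ \tau>0\ \Rightarrow\ g_m(t)<K,
\qquad\text{and}\qquad g_m(t)\le K\ \Rightarrow\ \tau>-\delta .
\]
\end{lemma}
\begin{proof}
By \eqref{eq:psi}, the map $u\mapsto\psi(u/c)$ sends $[c^2,1]$ into $[c,1]$ whenever $0<c<1$. By induction, $S_m$ is odd, maps $(0,1]$ into $(0,1]$, and maps $[\delta,1]$ into $[1/2,1]$. Therefore the $k$-th summand of $g_m$ is at most $4^{-K}<1/K$ if $t_k\ge\delta$, and less than $1$ if $t_k>0$. It is at least $1$ if $t_k\le0$, and at least $(3/2)^{2K}>K$ if $t_k\le-\delta$.
\end{proof}

We can now state the explicit formula.

\begin{theorem}\label{thm:outer}
Let $A:=A_1\cup\dots\cup A_s$ and $K:=|A|$, and let $m$ be the least integer with $2^m\ge s(H+2+\log K)$. On $(\R\setminus\{0\})^s$ define
\begin{equation}\label{eq:explicit}
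z_i:=\sum_{\alpha\in A_i}\psi(y^\alpha),\qquad
f_0:=K-g_m\bigl((\psi(y^\alpha))_{\alpha\in A}\bigr),\qquad
f_j:=\sigma_{s-d+j}(z),
\end{equation}
where $1\le i\le s$ and $1\le j\le d$. Then the following statements hold.
\begin{enumerate}[I.]
\item If $y\in\R^s_{>0}$, then $f_0(y),\ldots,f_d(y)$ are positive.
\item If $y\in Y(s,d,N)\setminus\R^s_{>0}$, then one of $f_0(y),\ldots,f_d(y)$ is negative.
\end{enumerate}
\end{theorem}
\begin{proof}
Part~I follows from Lemma~\ref{lem:test}, since all $\psi(y^\alpha)$ are positive.

For Part~II let $y\in Y(s,d,N)$ and assume that all $f_j(y)$ are non-negative. Put $\rho:=2^{-H}$ and $\delta:=2^{-2^m}\le(\rho/(4K))^s$. Lemma~\ref{lem:test} gives $\psi(y^\alpha)>-\delta$ for all $\alpha\in A$. Hence $z_i>-K\delta$ and $|z_i|\le K$ for all $i$. If $i$ is redundant, then by \eqref{eq:psi} some summand of $z_i$ has absolute value at least $\rho$. As $\rho>\delta$, this summand is positive, and $z_i\ge\rho-K\delta\ge\rho/2$.

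Let $1\le k\le s-d$. By Lemma~\ref{lem:redundant}, one of the products forming $\sigma_k(z)$ is at least $(\rho/2)^s$. There are fewer than $2^s$ other products, and each of them exceeds $-\delta K^s$. So $\sigma_k(z)>(\rho/2)^s-(2K)^s\delta\ge0$. For $k>s-d$ we have $\sigma_k(z)\ge0$ by assumption. Proposition~\ref{prop:bernig} yields $z_1,\ldots,z_s\ge0$.

Suppose that $y$ has a negative coordinate, and let $y_i$ be the first one. Then $y^\alpha<0$ for all $\alpha\in A_i$. Since $A_i$ contains the $i$-th unit vector, it is non-empty. Thus $z_i<0$, a contradiction.
\end{proof}

The sets $A_i$ are exponentially large, although at a given point only one vector of $A_i$ is needed. Lattice basis reduction can find integer relations, but a circuit cannot branch or round. We shall imitate comparisons by steep continuous ramps and repeat the whole computation with several slopes. The next lemma guarantees that for one of the slopes no comparison lands on the ramp.

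\begin{lemma}\label{lem:gap}
Let $\Gamma\in\N$ and $T_r:=(2s^2\Gamma^{2s})^r$. For every $w\in\R^s$ there is $r\in\{1,\ldots,s^2+1\}$ such that the open interval $(1/T_r,2/T_r)$ contains no quotient $\ip{\gamma}{w}/\ip{\gamma'}{w}$ with $\gamma,\gamma'\in\Z^s$ and $\|\gamma\|_1,\|\gamma'\|_1\le\Gamma$.
\end{lemma}
\begin{proof}
List the non-zero $\gamma\in\Z^s$ with $\|\gamma\|_1\le\Gamma$ in order of non-decreasing $|\ip{\gamma}{w}|$. Let $\gamma_1,\ldots,\gamma_s$ be those that are not in the linear span of their predecessors, and put $\theta_i:=|\ip{\gamma_i}{w}|$. Given $\gamma$, let $\gamma_i$ be the last of these vectors that does not come after $\gamma$. Then $\gamma$ is a linear combination of $\gamma_1,\ldots,\gamma_i$, and by Cramer's rule the coefficients have absolute value at most $\Gamma^s$. Thus
\[
\theta_i\le|\ip{\gamma}{w}|\le\kappa\theta_i,\qquad\text{where }\kappa:=s\Gamma^s .
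\]
Consequently the positive quotients are covered by at most $s^2$ intervals of the form $[\theta,\kappa^2\theta]$. Since $T_{r+1}=2\kappa^2T_r$, each of them meets at most one of the $s^2+1$ intervals $(1/T_r,2/T_r)$.
\end{proof}

For $u\in\R^s$ write $\tilde u:=(2u_1,u_2,\ldots,u_s)$. A tropical circuit has integer slopes, so it cannot recover $u_1$ from $\tilde u$ for all $u$. The following lemma says that a short list of circuits can do so on all the hyperplanes that matter to us.

\begin{lemma}\label{lem:half}
In time polynomial in $s$ and $\log H$ one can construct tropical circuits computing functions $G_1,\ldots,G_{s^2+1}$ with the following property. If $w\in\R^s$ satisfies $\ip{\alpha}{w}=0$ for some $\alpha\in\Z^s$ with $\|\alpha\|_1\le H$ and $\alpha_1$ odd, then $w_1+G_r(\tilde w)=0$ for some $r$.
\end{lemma}
\begin{proof}
Put $B:=2^{s^2}(4H)^s$, and let $b$ be the least integer with $2^b\ge16HB$. The vector $\alpha$ is used only in the analysis, not in the construction.

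\emph{Step 1: shrinking the support.} Let $u\in\R^s\setminus\{0\}$ satisfy $\ip{\alpha}{u}=0$, and let $a\in\Q^s$ satisfy
\begin{equation}\label{eq:a}
\bigl\|a-u/\|u\|_\infty\bigr\|_\infty\le3\cdot2^{-b}.
\end{equation}
Theorem~\ref{thm:lll}, applied to $a$ and $\eps=1/(4H)$, gives $v\in\Z^s$ and $1\le\lambda\le B$ with
\[
\bigl\|v-\lambda u/\|u\|_\infty\bigr\|_\infty\le\frac1{2H}.
\]
Since $v$ is integral, it follows that $v\ne0$, that $\|v\|_\infty\le B$, that $\ip{\alpha}{v}=0$, and that $v_k=0$ whenever $u_k=0$. We divide $v$ by the greatest common divisor of its entries, which preserves these properties. Now some entry of $v$ is odd. If $v_1$ were the only one, $\ip{\alpha}{v}$ would be odd. So there is a least $j\ge2$ with $v_j$ odd, and then $u_j\ne0$. Put
\begin{equation}\label{eq:step}
u':=v_ju-u_jv.
\end{equation}
Then $\ip{\alpha}{u'}=0$, and the support of $u'$ is contained in that of $u$ and misses $j$. Since $v_j-1$ is even and $j\ne1$, we have
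\[
u'-u=(v_j-1)u-u_jv=E(a)\,\tilde u
\]
for an integer matrix $E(a)$ that is computed from $a$ in polynomial time. For those $a$ for which the procedure meets $v=0$ or finds no index $j$, we set $E(a):=0$.

\emph{Step 2: a tropical circuit for Step 1.} For an integer $T\ge2^b$ we construct a tropical circuit with input $\tilde u$ and output $\Delta_T(\tilde u)\in\R^s$. It first forms $2u_1,\ldots,2u_s$ and $\mu:=2\|u\|_\infty$. For each $k$ it then sets $\eta_0:=2u_k+\mu$ and computes, for $l=1,\ldots,b$,
\begin{equation}\label{eq:compare}
\beta_l:=\min\bigl\{\mu,\max\{0,\,T(\eta_{l-1}-\mu)-\mu\}\bigr\},\qquad
\eta_l:=2(\eta_{l-1}-\beta_l).
\end{equation}
Suppose that $u\ne0$. We call the comparison \eqref{eq:compare} \emph{clean} if $(\eta_{l-1}-\mu)/\mu\notin(1/T,2/T)$. In that case either $\beta_l=0$ and $\eta_{l-1}\le(1+1/T)\mu$, or $\beta_l=\mu$ and $\eta_{l-1}>\mu$.

Assume that all $sb$ comparisons are clean. Induction gives $0\le\eta_l\le(2+2^l/T)\mu\le3\mu$. Since $\eta_0=\sum_{l=1}^b2^{1-l}\beta_l+2^{-b}\eta_b$, the vector $a$ with entries
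\[
a_k:=-1+\sum_{l=1}^b2^{1-l}\beta_l/\mu
\]
satisfies \eqref{eq:a}. Take a Boolean circuit that computes, from the $sb$ bits $\beta_l/\mu$, the binary digits of the positive and negative parts of the entries of $E(a)$. We run it on the values $0$ and $\mu$, using $\min$, $\max$, and $t\mapsto\mu-t$ for conjunction, disjunction, and negation. This yields $e\mu$ for each digit $e$. As $|\tilde u_k|\le\mu$, we obtain
\[
e\,\tilde u_k=\max\bigl\{-e\mu,\min\{\tilde u_k,e\mu\}\bigr\}.
\]
Doublings, additions, and subtractions now produce $E(a)\tilde u$, and this is the output of our circuit.

The circuit is defined on all inputs and is constructed in time polynomial in $s$, $\log H$, and $\log T$. If $\ip{\alpha}{u}=0$ and all comparisons are clean, then $u+\Delta_T(\tilde u)$ is the vector $u'$ from \eqref{eq:step}. Also, $\Delta_T(0)=0$.

\emph{Step 3: iteration.} Put $\Gamma:=2^{b+2}(2B)^s$, and let $T=T_r$ be one of the numbers from Lemma~\ref{lem:gap}. Define $u^{(0)}:=w$ and
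\[
u^{(n+1)}:=u^{(n)}+\Delta_T(\tilde u^{(n)})\qquad(0\le n<s).
\]
The vector $\tilde u^{(n+1)}$ is obtained from $\tilde u^{(n)}$ and the increment by additions. So a single tropical circuit with input $\tilde w$ computes all the increments. Let $G_r(\tilde w)$ be the sum of their first coordinates. Then $w_1+G_r(\tilde w)=u_1^{(s)}$.

Now let $\ip{\alpha}{w}=0$, and choose $r$ for $w$ according to Lemma~\ref{lem:gap}. We claim that every comparison in a round with $u^{(n)}\ne0$ is clean. Consider such a comparison, and assume that all earlier ones are clean. By \eqref{eq:step}, each coordinate of $u^{(n)}$ has the form $\ip{\gamma}{w}$ with $\gamma\in\Z^s$ and $\|\gamma\|_1\le(2B)^n$. So $2u^{(n)}_k$ and $\mu$ have this form with the bound $(2B)^s$. By \eqref{eq:compare} and induction on $l$, so does $\eta_{l-1}$, with the bound $(2^{l+1}-2)(2B)^s$. Thus $(\eta_{l-1}-\mu)/\mu$ is one of the quotients in Lemma~\ref{lem:gap}, and the comparison is clean.

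Consequently the support of $u^{(n)}$ shrinks in every round until it is empty. Hence $u^{(s)}=0$.
\end{proof}

\begin{remark}
The iteration \eqref{eq:step} is that of Frank and Tardos \cite{FT87}, with the pivot chosen by parity. Imitating Boolean gates by piecewise linear ones, and using several copies to cope with unreliable comparisons, is a familiar device; see \cite{DGP09}. For related recent work on circuits and efficient optimization see \cite{VEF26}. What matters here is that the circuits see $w_1$ only through $2w_1$. After exponentiation this means that they do not see the sign of $y_1$.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:inner}]
Put $M:=s^2+1$, and let $n$ bound the sizes of the circuits for $G_1,\ldots,G_M$. Let $W_r$ correspond to $G_r$ as in Proposition~\ref{prop:trop}. Put $C:=2^{n+2}H$, and let $m$ be the least integer with $2^m\ge s(C+1+\log M)$. We define
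\begin{align*}
R_{ir}&:=y_i\,W_r(y_i^2,\,y_1,\ldots,y_{i-1},\,y_{i+1}^2,\ldots,y_s^2),&
z_i&:=\frac1M\sum_{r=1}^M\psi(R_{ir}),\\
f_0&:=1-g_m\bigl(2^{-s}\sigma_1(z),\ldots,2^{-s}\sigma_{s-d}(z)\bigr),&
f_j&:=\sigma_{s-d+j}(z)\quad(1\le j\le d).
\end{align*}
Note that the $z_i$ and the arguments of $g_m$ lie in $[-1,1]$. The numbers $\log H$, $n$, and $m$ are polynomial in $s$ and $N$, and all $\sigma_k$ are computed by $O(s^2)$ operations. So a circuit with divisions for $f_0,\ldots,f_d$ is constructed in polynomial time.

We remove the divisions by computing numerators and denominators separately, according to the usual rules for fractions. This multiplies the size by a constant. Let $\Pi$ be the product of $y_1^2\cdots y_s^2$ and the squares of all denominators that occur. Let $Q_j$ be the product of $\Pi$, the numerator of $f_j$, and the denominator of $f_j$. If $y$ has a zero coordinate or causes a division by zero, then all $Q_j(y)$ vanish. Otherwise $Q_j(y)$ has the sign of $f_j(y)$. By Proposition~\ref{prop:trop}, every $y\in\R^s_{>0}$ falls under the second case.

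Let $y\in(Q_0,\ldots,Q_d)_{>0}$. Then all $f_j(y)$ are defined and positive. By Lemma~\ref{lem:test} all $\sigma_k(z)$ are positive, and by Proposition~\ref{prop:bernig} so are all $z_i$. If $y_i$ were the first negative coordinate of $y$, all arguments of $W_r$ in $R_{ir}$ would be positive. We would get $R_{ir}<0$ for all $r$, and so $z_i<0$. Hence $y\in\R^s_{>0}$.

Conversely, let $y\in Y(s,d,N)\cap\R^s_{>0}$. Then all $R_{ir}$, all $z_i$, and $f_1,\ldots,f_d$ are positive. Let $i$ be redundant for $y$, with corresponding vector $\alpha\in A_i$, and put
\begin{align*}
w&:=\log(y_i,\,y_1,\ldots,y_{i-1},\,y_{i+1}^2,\ldots,y_s^2),\\
\alpha'&:=(\alpha_i,\,\alpha_1,\ldots,\alpha_{i-1},\,\alpha_{i+1}/2,\ldots,\alpha_s/2)\in\Z^s .
\end{align*}
Then $\alpha'_1$ is odd, $\|\alpha'\|_1\le H$, and $|\ip{\alpha'}{w}|\le H$. Changing $w_1$ by at most $H$, we obtain a vector orthogonal to $\alpha'$, to which Lemma~\ref{lem:half} applies. By the Lipschitz bound in Proposition~\ref{prop:trop}, there is $r$ with $|w_1+G_r(\tilde w)|\le H+2^{n+1}H$. The same proposition then gives
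\[
|\log R_{ir}|\le H+2^{n+1}H+2^n\le C .
\]
By \eqref{eq:psi} we get $z_i\ge2^{-C}/M$. According to Lemma~\ref{lem:redundant}, this holds for at least $s-d$ indices. Hence
\[
2^{-s}\sigma_k(z)\ge\bigl(2^{-C-1}/M\bigr)^s\ge2^{-2^m}\qquad(1\le k\le s-d),
\]
and Lemma~\ref{lem:test} yields $f_0(y)>0$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{main:upper}]
Repeating a polynomial if necessary, we may assume $s>d$. Let $L$ be the size of the given circuit. Apply Theorem~\ref{thm:inner} with $N:=(d+1)(d+L)+3$, and return a circuit for
\[
q_j:=Q_j(p_1,\ldots,p_s)\qquad(0\le j\le d).
\]
If all $q_j(x)$ are positive, then so are all $p_i(x)$, by the second inclusion of Theorem~\ref{thm:inner}. The converse follows from Lemma~\ref{lem:image}(II) and the first inclusion.
\end{proof}

\begin{remark}
Let $p_1,\ldots,p_s$ be arbitrary real polynomials on a real algebraic set $V$ of dimension $d$. Any $d+1$ of them satisfy a non-trivial polynomial equation on $V$. After scaling these equations, Lemma~\ref{lem:image}(I) applies for all large $N$. So \eqref{eq:explicit} represents $P_0\cap V$ by $d+1$ inequalities once denominators are cleared. This proves the bound $d+1$ over $\R$ without quadratic forms or spaces of orderings.
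\end{remark}

\begin{proof}[Proof of Theorem~\ref{main:lower}]
We first outline the argument. A representation by only $d$ polynomials must distinguish each vertex with last coordinate $\sqrt n$ from its conjugate, and it must do so through orders of vanishing. Conjugating the constants of the circuit therefore produces doubly exponentially many patterns of vanishing, which is too many for a small circuit. The use of conjugation for lower bounds follows Heintz and Sieveking \cite{HS80}; see also \cite{BH99}.

Let $L$ be the size of a real circuit computing $q=(q_1,\ldots,q_d)$. We may assume that all $q_j$ are non-zero. In the open case this is automatic, and in the closed case a zero polynomial can be replaced by $1$.

\emph{Step 1: local expansions.} Let $\mathcal N$ be the set of primes $n\le2^{d-1}$. For $n\in\mathcal N$ let $b\in\{0,1\}^{d-1}$ satisfy $\ell(b)=n$, and put $v_n^\pm:=(b,\pm\sqrt n)$. Near $v=v_n^\pm$ we use the coordinates $u_j:=x_j-b_j$ for $j<d$ and $u_d:=\ell(x)-x_d^2$. In these coordinates
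\begin{equation}\label{eq:root}
x_d=\pm\sqrt n\,\Bigl(1+\frac1n\Bigl(\sum_{j<d}2^{j-1}u_j-u_d\Bigr)\Bigr)^{1/2},
\end{equation}
which is $\pm\sqrt n$ times a convergent power series with rational coefficients. For a non-zero $f\in\C[x]$, let $\nu_v(f)$ be the lexicographically least exponent in the expansion of $f$ in powers of $u$. Then $\nu_v$ is additive on products. The product of $f$ and $f(x_1,\ldots,x_{d-1},-x_d)$ is even in $x_d$, so it is a non-zero polynomial in $u$ of degree at most $2\deg f$. Hence all entries of $\nu_v(f)$ are at most $2\deg f$. For $\deg f\le2^L$ they are at most $E:=2^{L+1}$.

\emph{Step 2: a parity condition.} Let $M_v(q)$ be the matrix over $\mathbb F_2$ with rows $\nu_v(q_1),\ldots,\nu_v(q_d)$. We claim that
\begin{equation}\label{eq:parity}
M_v(q)\text{ is invertible for }v=v_n^+\text{ and singular for }v=v_n^-.
\end{equation}
For $e\in\{\pm1\}^d$ consider the curve given by $u_k=e_kt^{(E+1)^{d-k}}$, $1\le k\le d$, with small $t>0$. Along it the lexicographically least term $c_ju^{\nu_v(q_j)}$ dominates $q_j$. So $q_j$ has the sign of $c_je^{\nu_v(q_j)}$ there. The map that sends $e$ to the vector of these $d$ signs is a translate of the endomorphism of the group $\{\pm1\}^d$ given by $M_v(q)$.

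At $v_n^+$ exactly one of the curves lies in $P_0$, and the others lie outside $P$. So one fibre of the map is a single point, and the endomorphism is injective. At $v_n^-$ all curves lie outside $P$, so the map is not surjective. This proves \eqref{eq:parity}.

\emph{Step 3: conjugation and counting.} For each $\mathcal S\subseteq\mathcal N$ choose a field automorphism $\phi$ of $\C$ that fixes $\sqrt n$ for $n\in\mathcal S$ and negates $\sqrt n$ for $n\in\mathcal N\setminus\mathcal S$. Let $q^\phi$ arise by applying $\phi$ to the coefficients of $q$. By \eqref{eq:root} we have $\nu_{\phi(v)}(q_j^\phi)=\nu_v(q_j)$. Therefore \eqref{eq:parity} shows that $M_{v_n^+}(q^\phi)$ is invertible if and only if $n\in\mathcal S$.

Replace the real constants of the circuit by at most $L$ indeterminates. Each $q^\phi$ is obtained by giving them complex values. For $n\in\mathcal N$, $1\le j\le d$, and $\gamma\in\{0,\ldots,E\}^d$, consider the coefficient of $u^\gamma$ in the expansion of the $j$-th output at $v_n^+$. It is a polynomial of degree at most $2^L$ in the indeterminates. By Step~1, knowing which of these polynomials vanish for $q^\phi$ determines all matrices $M_{v_n^+}(q^\phi)$, and hence $\mathcal S$. Theorem~\ref{thm:patterns} gives
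\[
2^{|\mathcal N|}\le\bigl(2^{d-1}d\,(E+1)^d\,2^L+1\bigr)^L\le2^{6dL^2}.
\]
Chebyshev's estimate $2^k\le\binom{2k}{k}\le(2k)^{\pi(2k)}$, with $2k=2^{d-1}$, gives $|\mathcal N|\ge2^{d-2}/(d-1)$. Thus $L^2\ge2^d/(24d^2)$, and the assertion follows.
\end{proof}

For Theorem~\ref{main:fixed} we need to expand the formula \eqref{eq:explicit}.

\begin{lemma}\label{lem:dense}
Fix integers $0\le k\le d$. There is a polynomial-time algorithm, with dense input and output, that gets $p_1,\ldots,p_s,h\in\Z[x]$ such that $Z:=\{x\in\R^d:h(x)=0\}$ has dimension at most $k$, and returns $q_0,\ldots,q_k\in\Z[x]$ with the following properties.
\begin{enumerate}[1.]
\item All $q_j$ are positive on $(p_1,\ldots,p_s)_{>0}$, and they vanish wherever some $p_i$ vanishes.
\item If $x\in Z$, all $p_i(x)$ are non-zero, and some $p_i(x)$ is negative, then some $q_j(x)$ is negative.
\end{enumerate}
\end{lemma}
\begin{proof}
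We may assume $s>k$. The image of $Z$ under any $k+1$ of the $p_i$ has no interior points in $\R^{k+1}$. So Theorem~\ref{thm:qe} provides a non-zero integer polynomial vanishing on it. By Lemma~\ref{lem:image}(I) we find $N$, with $2^N$ polynomial in the input size, such that $(p_1(x),\ldots,p_s(x))\in Y(s,k,N)$ whenever $x\in Z$ and all $p_i(x)$ are non-zero. We use \eqref{eq:explicit} with $k$ in place of $d$. The numbers $H$, $K\le(s(2H+1))^{k+1}$, and $2^m$ are polynomial in the input size.

Write $y^\alpha$ as a quotient of two monomials, and apply repeatedly the identity
\[
\psi(ca/b)=\frac{2cab}{b^2+c^2a^2}.
\]
This expresses each $\psi(y^\alpha)$ and each $S_m(\psi(y^\alpha))$ as a quotient of integer polynomials, with a denominator that is positive on $(\R\setminus\{0\})^s$. Each of the $m+1$ applications at most doubles the degree, and it turns a bound $\lambda$ on $\log\|\cdot\|_1$ into at most $2\lambda+2^m+1$. Hence degrees and bit sizes are polynomially bounded.

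Let $\Pi$ be the product of $y_1^2\cdots y_s^2$ and the $2K$-th powers of these $2K$ denominators. Then $\Pi f_j$ is an integer polynomial divisible by $y_1\cdots y_s$, and we put $q_j:=(\Pi f_j)(p_1,\ldots,p_s)$. Properties 1 and 2 follow from Theorem~\ref{thm:outer}. To compute the $q_j$, we substitute the $p_i$ at the start and work in $\Z[x]$. The symmetric functions are read off from $\prod_i(b_it+a_i)$, where $z_i=a_i/b_i$ and $b_i$ is the product of the denominators of the summands of $z_i$. This takes polynomially many operations on polynomials of polynomial degree and bit size in at most $d+1$ variables.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:fixed}]
For $P_0$ apply Lemma~\ref{lem:dense} with $k=d$ and $h=0$.

For $P$ we descend through the dimensions, as in the classical proof of the bound $d(d+1)/2$. We construct non-negative integer polynomials $h_d=0,h_{d-1},\ldots,h_0,h_{-1}=1$ whose real zero sets $Z_k$ satisfy $\dim Z_k\le k$. In round $k=d,\ldots,0$ we also construct $k+1$ polynomials that are non-negative on $P$, and such that at each point of $Z_k\setminus(Z_{k-1}\cup P)$ one of them is negative. Every point of $\R^d$ lies in $Z_k\setminus Z_{k-1}$ for some $k$. So these $\sum_{k=0}^d(k+1)=(d+1)(d+2)/2$ polynomials represent $P$. As $d$ is fixed, it suffices to carry out one round in polynomial time.

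\emph{Step 1: the polynomial $h:=h_{k-1}$.} Let $C_i$ be the closure of $\{x\in Z_k:p_i(x)<0\}$, and let $X:=\bigcup_i\{x\in C_i:p_i(x)=0\}$. Taking the closure of a non-empty semi-algebraic set adds a set of smaller dimension \cite[Proposition~2.8.13]{BCR98}. Hence $\dim X<k$. If $k=0$, then $X$ is empty, and we take $h=1$.

If $k\ge1$, then for each set $J$ of $k$ coordinates the projection of $X$ to $\R^J$ has no interior points. Theorem~\ref{thm:qe} gives a non-zero integer polynomial $F_J$ in these coordinates that vanishes on $X$. Put $h:=\sum_JF_J^2$. No projection of the zero set of $h$ to $k$ coordinates has interior points, so this set has dimension less than $k$. In both cases $h$ vanishes on $X$. Thus $p_i<0$ at all points of $C_i$ where $h>0$.

\emph{Step 2: an effective {\L}ojasiewicz inequality.} Fix $i$, and put $\omega:=(1+x_1^2+\dots+x_d^2)(1+h)$. For $t>0$ the set $\{x\in C_i:\omega(x)\le t\,h(x)\}$ is compact, and $p_i$ has no zero on it. Whenever this set is non-empty, let $\varphi(t)$ be the maximum of $1/|p_i|$ on it. By Theorem~\ref{thm:qe} we find a non-zero $F\in\Z[t,u]$ vanishing on the graph of $\varphi$. Put $c:=2\|F\|_1$ and $e:=\deg F$.

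For $t\ge c$, the leading coefficient of $F$ with respect to $u$ has absolute value at least one. Cauchy's bound for roots then gives $\varphi(t)\le ct^e$. Taking $t=c\,\omega(x)/h(x)$, we obtain
\begin{equation}\label{eq:loj}
h(x)^e\le c^{e+1}\omega(x)^e\,|p_i(x)|\qquad\text{for all }x\in C_i\text{ with }h(x)>0 .
\end{equation}

\emph{Step 3: perturbation.} With the numbers $c$ and $e$ belonging to $i$, put
\[
\hat p_i:=2c^{e+1}\omega^ep_i+h^e .
\]
These polynomials are non-negative on $P$. Let $x\in Z_k\setminus Z_{k-1}$. If $p_i(x)\ge0$, then $\hat p_i(x)>0$. If $p_i(x)<0$, then $\hat p_i(x)<0$ by \eqref{eq:loj}. So Lemma~\ref{lem:dense}, applied to $\hat p_1,\ldots,\hat p_s$ and $h_k$, returns $k+1$ polynomials as required.
\end{proof}

\begin{remark}\label{rem:rational}
It is known that rational coefficients raise the stability index from $d$ to $d+1$; see \cite[Chapter~VI]{ABR96}. For $d\ge2$ this also follows from \eqref{eq:parity}, because rational polynomials have the same matrix $M_v$ at $v_2^+$ and $v_2^-$. For $d=1$ the half-line $(x_1,x_1^2-2)_{>0}$ is an example.

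For completeness we adapt Scheiderer's example \cite{Sch89} to show that $(d+1)(d+2)/2$ is optimal over $\Q$ as well. The polynomial $f(t)=t^3-3t+1$ is irreducible and has roots $\theta_0<0<\theta_1<1<\theta_2<2$. Let $P$ be represented by $x_1$, $f(x_1)$, $(x_1-1)f(x_1)^2$ and, for $2\le k\le d$, by
\[
x_k,\qquad x_k(x_1-3k),\qquad x_k\bigl((x_1-3k)^2-2\bigr),\qquad x_k(x_j-k)\quad(1<j<k).
\]
Put $V_{-1}:=\emptyset$, $V_0:=\{\theta_0,\theta_1,\theta_2\}\times\{0\}$, and $V_k:=\R^k\times\{0\}$ for $k\ge1$. Say that a polynomial has \emph{level} $k$ if it vanishes identically on $V_{k-1}$ but not on $V_k$. We show that a representation of $P$ over $\Q$ has at least $k+1$ members of level $k$, for $0\le k\le d$.

We have $P\cap V_1=\{\theta_1\}\cup[\theta_2,\infty)$. Some member is negative at $\theta_0$, which settles $k=0$. By conjugacy, the members of level $0$ do not vanish at $\theta_1$ or $\theta_2$, so they are positive there. Hence there is a member of level $1$. If it were the only one, its restriction to $V_1$ would vanish to even order at $\theta_1$ and to odd order at $\theta_2$, contradicting conjugacy.

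For $k\ge2$ consider the two points $(3k\pm\sqrt2,k,\ldots,k,0)$ of $V_k=\R^k$, with the local coordinates $x_k$, $(x_1-3k)^2-2$, $x_2-k,\ldots,x_{k-1}-k$, in this order. As in the proof of Theorem~\ref{main:lower}, we get $2\cdot2^k$ curves, which we index by $\mathbb F_2^{k+1}$. Exactly one of them lies in $P$. Members of level greater than $k$ vanish on all the curves. A member of level less than $k$ has the same least term as its restriction to $V_{k-1}$. Since $P$ contains a neighbourhood of both points in $V_{k-1}$, such a member is positive on all the curves. A member of level $k$ has the same least exponent at the two conjugate points, so its sign is an affine function on $\mathbb F_2^{k+1}$. At least $k+1$ affine equations are needed to single out one point.
\end{remark}

\begin{remark}
The algorithm of Theorem~\ref{main:upper} is not meant to be practical. Its running time has a large exponent, and the polynomials it returns can have exponential degree. It also reads the whole system, so it does not give small circuits for implicitly described polytopes with exponentially many facets.
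\end{remark}

\end{document}
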